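\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hh}{\widehat{\mathfrak h}}
\newcommand{\hn}{\widehat{\mathfrak n}}
\newcommand{\hv}{h^\vee}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\vs}{\varsigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
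\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\MM}{\mathbb M}
\newcommand{\VV}{\mathbb V}
\newcommand{\sM}{\mathsf M}
\newcommand{\bQ}{\overline Q}
\newcommand{\bv}{\mathbf v}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Bethe ansatz for affine Gaudin models]
{The Bethe ansatz for affine Gaudin models with irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bethe vectors of the Gaudin model for any untwisted affine Lie algebra are joint eigenvectors of an infinite family of local Hamiltonians, and that the eigenvalues are the hypergeometric periods of the corresponding opers for the Langlands dual affine Lie algebra. The levels, the number of Bethe roots and the orders of the singularities are arbitrary. For regular singularities, this proves the eigenvalue conjecture of Lacroix, Vicedo and Young. The Hamiltonians are obtained from a BRST complex, which takes the place of the Feigin--Frenkel center.
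\end{abstract}

\maketitle

\section{Introduction}

Feigin, Frenkel and Reshetikhin \cite{FFR} obtain the higher Gaudin Hamiltonians of a simple Lie algebra from the center of the affine vertex algebra at the critical level. They show that the eigenvalues on Bethe vectors are the coefficients of an oper for the Langlands dual Lie algebra. The construction is extended to irregular singularities in \cite{Ry,FFTL}, and the resulting algebras are the subject of the dualities of Vicedo and Young \cite{VY} and of Cheong and Lam \cite{ChL}.

When the simple Lie algebra is replaced by an affine one, Gaudin models become two-dimensional field theories \cite{FF3}. Many integrable sigma models arise in this way, often with irregular singularities \cite{Vi}. The quadratic Hamiltonians and the Bethe vectors still make sense, but the argument of \cite{FFR} does not apply. Building on \cite{FF3}, Lacroix, Vicedo and Young \cite{LVY1} conjecture that there are local Hamiltonians for every exponent, whose eigenvalues on Bethe vectors are hypergeometric periods of affine opers. In \cite{LVY2} they construct the cubic Hamiltonians in type A and verify the eigenvalues for at most one Bethe root. Quartic Hamiltonians for $\widehat{\mathfrak{sl}}_2$ are found in \cite{KLT,FY}; see also \cite{LM}.

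Our goal is to prove the eigenvalue conjecture for all untwisted affine types, all exponents and any number of Bethe roots, with singularities of any order.

We now state the results. Let $\hg=\hn_-\oplus\hh\oplus\hn_+$ be an untwisted affine Kac--Moody algebra with central element $K$, simple roots $\alpha_0,\ldots,\alpha_\ell$ and dual Coxeter number $\hv$. Fix distinct points $z_1,\ldots,z_N\in\C$, positive integers $\nu_1,\ldots,\nu_N$, and $\chi\in\hh^*$, extended by zero on the root spaces. Put $U=\C\setminus\{z_1,\ldots,z_N\}$. Consider the direct sum of Takiff algebras $\bigoplus_i\hg[t]/(t-z_i)^{\nu_i}\hg[t]$ and the currents
\begin{equation}\label{current}
X(z)=\chi(X)+\sum_{i=1}^N\sum_{p=0}^{\nu_i-1}\frac{X^{(i,p)}}{(z-z_i)^{p+1}},\qquad X\in\hg,
\end{equation}
where $X^{(i,p)}$ is the image of $X\otimes(t-z_i)^p$ in the $i$th summand. Let $M$ be a highest weight module over this direct sum. Its generator $\bv$ satisfies $\hn_+(z)\bv=0$ and $H(z)\bv=\La(z)(H)\bv$ for $H\in\hh$, where $\La(z)$ is an $\hh^*$-valued rational function. Set
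$$
\vp(z)=\La(z)(K),\qquad \cP(z)=\exp\int\vp(z)\,dz,\qquad D_j=\pa_z-\frac{j}{\hv}\vp(z).
$$
A \emph{cycle of spin $j$} is a contour $\Gamma$ in $U$, together with a branch of $\cP^{-j/\hv}$, such that $\int_\Gamma\cP^{-j/\hv}D_jb\,dz=0$ for every rational function $b$ without poles on $\Gamma$. Pochhammer contours and contours of rapid decay are examples.

Let $i_1,\ldots,i_n\in\{0,\ldots,\ell\}$, and let $w_1,\ldots,w_n$ be distinct points of $U$ satisfying the Bethe equations
\begin{equation}\label{BAE}
(\La(w_k)|\alpha_{i_k})=\sum_{l\ne k}\frac{(\alpha_{i_l}|\alpha_{i_k})}{w_k-w_l},\qquad 1\le k\le n.
\end{equation}
These data define a Bethe vector $\psi\in M$ (see Section \ref{verma}) and a Miura oper $\pa_z+p_{-1}+u(z)$ for the Langlands dual of $\hg$, where
\begin{equation}\label{miura}
u(z)=-\La(z)+\sum_{k=1}^n\frac{\alpha_{i_k}}{z-w_k}.
\end{equation}
Let $\fa_j$ be the part of degree $j\ge1$ of the principal Heisenberg subalgebra of the dual algebra. Every $\xi\in\fa_j^*$ gives a coefficient $v_\xi(u)$ of the quasi-canonical form of the oper; see Section \ref{opers}.

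\begin{thm}[Theorem \ref{main}]\label{main1}
For every nonzero $\xi\in\fa_j^*$ there is a local operator $S_\xi(z)$ of degree $j+1$ in the currents, given by a universal expression in the currents, $\vp$ and their derivatives, such that
$$
\Big(\int_\Gamma\cP(z)^{-j/\hv}S_\xi(z)\,dz\Big)\psi=\Big(\int_\Gamma\cP(z)^{-j/\hv}v_\xi(u(z))\,dz\Big)\psi
$$
for every solution of \eqref{BAE} and every cycle $\Gamma$ of spin $j$ avoiding $w_1,\ldots,w_n$.
\end{thm}

Here \emph{local} means that $S_\xi(z)$ is the zero Fourier mode of a state of a vertex algebra. Theorem \ref{main1} presupposes a construction of the Hamiltonians for all exponents. We give one, and it yields the other properties predicted in \cite{LVY1}.

\begin{thm}[Theorem \ref{comm}]\label{main2}
The operators $\int_\Gamma\cP^{-j/\hv}S_\xi\,dz$ commute with one another and with the quadratic Gaudin Hamiltonians. If $\chi=0$, they also commute with the diagonal action of $\hg$.
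\end{thm}

The case $\chi=0$, $\nu_1=\cdots=\nu_N=1$ is the setting of the conjectures in \cite[\S5]{LVY1}. The general case is an affine counterpart of the Bethe ansatz in \cite{FFTL}. Our construction is recursive and gives no closed formula for $S_\xi$. We make no claim about completeness of the Bethe vectors.

Several ingredients come from earlier work. Our complex is modelled on the small BRST complex of quantum Hamiltonian reduction \cite{KW}, and its first two differentials resemble the tree-level and one-loop differentials of holomorphic BF theory \cite{BF}. The leading symbols of the Hamiltonians generalize the densities of \cite{EHMM,LMV}. In the simply laced case, they are Dubrovin's twisted periods \cite{Du}, whose polynomial instances are classified in \cite{FS}. The vanishing of obstructions is in the spirit of Getzler's Darboux theorem \cite{Ge}. The description of Bethe vectors follows \cite{FFR}, and the Riccati equation in Section \ref{ident} is the reproduction procedure of \cite{MV}.

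The paper has four further sections. Section \ref{pre} collects background material. In Section \ref{brst}, we construct the BRST complex and reduce it to a Kostant slice. In Section \ref{local}, we construct the Hamiltonians and prove Theorem \ref{main2}. In Section \ref{bethe}, we prove Theorem \ref{main1}.

\medskip
\noindent{\bf Notations.}
The ground field is $\C$, and repeated Lie algebra indices are summed. We write $T$ for the translation operator of a vertex algebra. Divided differences are denoted by $g[z,w]=(g(z)-g(w))/(z-w)$ and $g[z,w,w]=\pa_wg[z,w]$. We write $\im(T,D)$ for $\im T+\im D$.

\section{Preliminaries}\label{pre}

In this section, we recall affine opers, Fourier modes and variational derivatives, and we determine the leading symbols of the Hamiltonians.

\subsection{Affine opers}\label{opers}

Let $\fg$ be a simple Lie algebra with adjoint group $G$, Cartan subalgebra $\fh$, Weyl group $W$, Coxeter number $h$ and exponents $m_1\le\cdots\le m_\ell=h-1$. Choose generators $P_i$ of $\C[\fg]^G=\C[\fh]^W$, homogeneous of degree $m_i+1$. Normalize the invariant form so that the Killing form is $2\hv(\,\cdot\,|\,\cdot\,)$. For an orthonormal basis $\{I_a\}$, put $\ka_{abe}=([I_a,I_b]|I_e)$. Then
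\begin{equation}\label{traces}
\ka_{ade}\ka_{bde}=-2\hv\delta_{ab},\qquad \operatorname{tr}(\ad I_a\ad I_b\ad I_e)=\hv\ka_{abe}.
\end{equation}
The algebra $\hg$ is spanned by $K$, the derivation $\mathsf d$, and the modes $X_n$ for $X\in\fg$, $n\in\mathbb Z$. We identify $\hh$ with $\hh^*$ and fix $\rho$ with $\rho(\alpha_i^\vee)=1$ for all $i$.

The Langlands dual of $\hg$ has Cartan subalgebra $\hh^*$ and Chevalley generators $\check e_i,\check f_i$, with $[\check e_i,\check f_i]=\alpha_i$ and $[u,\check e_i]=u_i\check e_i$, where $u_i=u(\alpha_i^\vee)$. We work modulo its center. Let $p_{-1}=\sum_i\check f_i$, and let $\fa_j$ be the centralizer of $p_{-1}$ in principal degree $j\ge1$. By the tables in \cite[Chapter 14]{Ka},
\begin{equation}\label{mult}
\dim\fa_j=\#\{i\mid m_i\equiv j \bmod h\}.
\end{equation}

Write $u=\bar u-\vp\rho/\hv$ with $\bar u(K)=0$. Let $\cR$ be the algebra of differential polynomials in $\bar u$ and $\vp$, graded by \emph{weight}, where $\bar u$, $\vp$ and $\pa$ have weight one. By \cite[\S3]{LVY1}, a gauge transformation of positive principal degree brings $\pa+p_{-1}+u$ to the quasi-canonical form
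$$
\pa+p_{-1}-\frac{\vp}{\hv}\rho+\sum_{j\ge1}v_j,\qquad v_j\in\fa_j\otimes\cR,
$$
and $v_j$ is unique modulo $\im D_j$. For $\xi\in\fa_j^*$, put $v_\xi=\xi(v_j)$. We take it to be homogeneous of weight $j+1$.

For $0\le i\le\ell$, adjoin to $\cR$ an element $g$ with $g^2=0$ and $\pa g=-u_ig$, and define
$$
\Theta_iE=E(u+g\alpha_i)-E(u),\qquad E\in\cR.
$$
We call $E$ of weight $j+1$ \emph{invariant} if $\Theta_iE\in D_j(g\cR)$ for all $i$. The gauge transformation $\exp(g\check e_i)$ replaces $u$ by $u+g\alpha_i$, so $v_\xi$ is invariant. For $\vp=0$, the $\Theta_i$ are the screening operators of affine Toda theory and the $v_\xi$ are the Hamiltonian densities of the modified KdV hierarchy.

\begin{thm}[\cite{FF1,FF2}; see also \cite{DS,EF}]\label{FF}
Set $\vp=0$.
\begin{enumerate}[\normalfont(i)]
\item A differential polynomial in $\bar u$ killed by all $\Theta_i$ is constant.
\item The map $\xi\mapsto v_\xi$ is an isomorphism from $\fa_j^*$ onto the space of invariant elements of weight $j+1$ modulo $\im\pa$.
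\end{enumerate}
\end{thm}

\begin{cor}\label{FFphi}
Let $E\in\cR$ be invariant of weight $j+1$. If $E|_{\bar u=0}=0$ and $E|_{\vp=0}\in\im\pa$, then $E\in D_j\cR$.
\end{cor}

\begin{proof}
Let $E_k$ be the component of $E$ of lowest degree $k$ in $\vp$ and its derivatives. We claim that $E_k\in\im\pa$. For $k=0$ this is assumed, so let $k\ge1$. The operator $\pa-\bar u_i$ is injective on $\cR$. Hence $E_k$ satisfies the invariance conditions of the case $\vp=0$, with $\vp$ as a spectator. The variational derivative $\delta E_k/\delta\vp$ is then killed by all the screening operators. It is independent of $\bar u$ by Theorem \ref{FF}(i), and it vanishes at $\bar u=0$, so it is zero. Euler's identity proves the claim.

Write $E_k=\pa b$. Then $E-D_jb$ satisfies the hypotheses with a larger $k$. As $k\le j+1$, the process stops.
\end{proof}

\subsection{Fourier modes}\label{fourier}

Let $V$ be an affine vertex algebra acting on a smooth module. The change of coordinate from the plane to the cylinder assigns to each $a\in V$ operators $a_{[n]}$, its \emph{Fourier modes} \cite{Zh}, \cite[\S3]{LVY2}. For a current they are the usual modes. The modes of $\no{ab}$ are normally ordered sums of products of modes of $a$ and $b$, plus constant multiples of modes of the states $a_{(k)}b$, $k\ge0$. Moreover,
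\begin{equation}\label{modes}
(Ta)_{[n]}=-na_{[n]},\qquad [a_{[0]},b_{[n]}]=(a_{(0)}b)_{[n]}.
\end{equation}

\subsection{Variational derivatives}\label{var}

Let $\cN$ be a vector space with commuting operators $T$ and $D$. Let $A$ be the free supercommutative algebra on variables $T^r\pa^qx$, with $x$ in a finite set. On $A\otimes\cN$, put $T=T\otimes1+1\otimes T$ and $D=\pa\otimes1+1\otimes D$. Write $\int a$ for the class of $a$ modulo $\im(T,D)$. The variational derivative
$$
\frac{\delta a}{\delta x}=\sum_{r,q}(-T)^r(-D)^q\frac{\pa a}{\pa(T^r\pa^qx)}
$$
depends only on $\int a$. For a derivation $\mathsf v$ commuting with $T$ and $\pa$, we have $\int\mathsf va=\int\sum_x\mathsf v(x)\,\delta a/\delta x$. Taking $\mathsf v$ to be a grading operator gives \emph{Euler's identity}, which recovers a homogeneous class of nonzero degree from its variational derivatives.

\begin{lem}\label{free}
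The part of $A\otimes\cN$ of positive degree in the variables is a direct summand of a free $\C[T,D]$-module. In particular, on this part $T$ and $D$ are injective, and each is injective modulo the image of the other.
\end{lem}

\begin{proof}
Let $L$ be the span of the variables. The part of degree $k$ is a direct summand of $L^{\otimes k}\otimes\cN$. The module $L$ is free, and over a Hopf algebra the tensor product of a free module with any module is free.
\end{proof}

\subsection{Twisted periods}\label{periods}

At a regular point $x\in\fh$, define
$$
F(X,Y,Z)=\sum_{\alpha>0}\frac{\alpha(X)\alpha(Y)\alpha(Z)}{\alpha(x)},\qquad X,Y,Z\in\fh,
$$
where $\alpha$ runs over the positive roots of $\fg$. Note that $F(x,Y,Z)=\hv(Y|Z)$. Let $\cW_j$ be the space of $f\in\C[\fh]^W$, homogeneous of degree $j+1$, whose Hessian satisfies
\begin{equation}\label{pde}
f''(X,Y)=\frac{j}{\hv}F(\nabla f,X,Y).
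\end{equation}

\begin{lem}\label{dimW}
We have $\dim\cW_j=\dim\fa_j$.
\end{lem}

\begin{proof}
Define a connection on $\fh$-valued functions by $(\mathbf D_X\zeta|Y)=(\pa_X\zeta|Y)-\frac j{\hv}F(\zeta,X,Y)$. It is the Knizhnik--Zamolodchikov connection of the reflection representation, so it is flat. The gradient identifies $\cW_j$ with the flat sections in the space $\Omega_j$ of equivariant polynomial maps of degree $j$.

Write $\zeta=\sum_k\zeta_k\nabla P_k$ and $s=P_\ell$, and let $P'=(P_1,\ldots,P_{\ell-1})$. Pairing with the $\nabla P_i$, the equation $\mathbf D_{\pa/\pa s}\zeta=0$ becomes $\mathsf g\,\pa_s\zeta+C\zeta=0$. Here $\mathsf g_{ik}=(\nabla P_i|\nabla P_k)$, and $C_{ik}$ is the coefficient of $ds$ in the invariant polynomial $1$-form $X\mapsto(\mathbf D_X\nabla P_k|\nabla P_i)$. For degree reasons, $C$ is independent of $s$ and $\mathsf g$ is affine in $s$. The determinant of $\pa_s\mathsf g$ is a nonzero constant \cite{Sa}. So the equation reads
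$$
\mathcal D\zeta:=(s+A)\pa_s\zeta-B\zeta=0,
$$
with matrices $A,B$ over $\C[P']$.

On the axis $P'=0$, we have $A=0$ by degree. There the Euler field is $hs\pa_s$, and $\mathbf D$ along the Euler field is the degree operator minus $j$. Hence $B=\operatorname{diag}((j-m_k)/h)$ on the axis. Consider a monomial $\mu(P')s^r\nabla P_k$ of total degree $j-e$. It follows that $\mathcal D$ multiplies it by $-(\deg\mu+e)/h$, modulo monomials with larger $\deg\mu$.

Taking $e=0$, we see that $\dim(\ker\mathcal D\cap\Omega_j)$ is the number of monomials $s^r\nabla P_k$ of degree $j$. This is the number in \eqref{mult}. Let $\zeta$ lie in this kernel. Then $\mathbf D_{\pa/\pa P_i}\zeta$ is killed by $\mathcal D$, is regular near the punctured axis, and has $e=m_i+1>0$. Its lowest Taylor term in $P'$ must therefore vanish. Thus $\zeta$ is flat.
\end{proof}

The expressions $\sM(X)_{ik}=F(\nabla P_i,\nabla P_k,X)$ are invariant polynomial $1$-forms on $\fh$. We regard $\sM(X)$ as a symmetric matrix which is polynomial in the $P_i$ and linear in the coordinates $X_i=dP_i(X)$.

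\begin{lem}\label{detM}
The polynomial $\det\sM(X)$ is nonzero and has no nonconstant factor independent of $X$.
\end{lem}

\begin{proof}
For the Euler field $X=x$, we have $\sM(x)=\hv\mathsf g$, which is invertible off the discriminant. At a point lying on exactly one wall $\alpha=0$, use $y=\alpha^2$ and orthonormal coordinates on the wall as local coordinates on $\fh/W$. On the wall, $\sM(x)=\hv\operatorname{diag}(0,1,\ldots,1)$, while the $(y,y)$ entry of $\sM(\pa/\pa y)$ is $2(\alpha|\alpha)^2$. So $\det\sM(x+\epsilon\,\pa/\pa y)\ne0$ there for small $\epsilon\ne0$. Hence no hypersurface in $\fh/W$ annihilates $\det\sM(X)$ for all $X$.
\end{proof}

\section{A BRST complex for affine Gaudin models}\label{brst}

In this section, we introduce a differential graded vertex algebra and compute the first two terms of its differential.

\subsection{The complex}\label{complex}

Let $Z$ be a set of one or two points, $\{z\}$ or $\{z,w\}$. Let $R_Z$ be the polynomial algebra in the variables $\pa^q\vp(p)$, $p\in Z$, with $(z-w)^{\pm1}$ adjoined in the second case. Adjoin also odd variables $\pa^q\tau(p)$. Over this ring, let $\cC^\tau_Z$ be the vertex superalgebra freely generated by even fields $\pa^qJ_a(p)$ and odd fields $\pa^qc_a(p)$, with $[c_\la c]=0$ and
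\begin{equation}\label{ope}
\begin{aligned}
[J_a(z)_\la J_b(w)]&=-\ka_{abe}J_e[z,w]-\la\delta_{ab}\vp[z,w],\\
[J_a(z)_\la c_b(w)]&=-\ka_{abe}c_e[z,w]-\la\delta_{ab}\tau[z,w].
\end{aligned}
\end{equation}
These formulas may be differentiated, and at coinciding points they are expanded by Taylor's formula. They define an affine vertex superalgebra: $J_a(p)$ is $I_a\otimes(p-t)^{-1}$, and $c_a(p)$ is its product with an odd parameter. Let $\cC_Z$ be the quotient by $\tau$, and let $\cV_Z\subset\cC_Z$ be the subalgebra generated by the fields $J$. The currents \eqref{current} make $M$, with its coefficients extended to rational functions, a module over $\cV_Z$.

We write $J=J_aI_a$ and $c=c_aI_a$. The \emph{ghost number} counts the factors $c$ and $\tau$.

\begin{prop}\label{Q}
There is an odd derivation $Q$ of $\cC^\tau_Z$, linear over the base ring and commuting with each $\pa_p$, such that $Q^2=0$ and
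\begin{equation}\label{Qdef}
Qc=-\tfrac12[c,c]-\tau Tc,\qquad QJ=-\no{[c,J]}+\hv T\pa c+\vp Tc-\tau TJ.
\end{equation}
\end{prop}

\begin{proof}
We first check compatibility with \eqref{ope}. Put $\mathsf A_{de}=\ka_{adg}\ka_{bge}$ and $\mathsf B_{de}=\ka_{bdg}\ka_{age}$, so that $\mathsf B_{de}-\mathsf A_{de}=\ka_{abg}\ka_{gde}$. By \eqref{traces}, the double contraction in the Wick formula for $[J_a(z)_\la QJ_b(w)]$ equals
$$
\hv\la\big(\ka_{abe}c_e[z,w,w]+\la\delta_{ab}\tau[z,w,w]\big).
$$
It cancels part of the contribution of $\hv T\pa c_b$, and we obtain
\begin{align*}
[J_a(z)_\la QJ_b(w)]={}&-\mathsf A_{de}\no{c_d[z,w]J_e(w)}+\mathsf B_{de}\no{c_d(w)J_e[z,w]}-\hv\ka_{abe}Tc_e[z,w,w]\\
&+\la\ka_{abe}\big(\vp[z,w]c_e(w)-\tau[z,w]J_e(w)\big)\\
&-(\la+T)\ka_{abe}\big(\vp(w)c_e[z,w]-\tau(w)J_e[z,w]\big)\\
&+\la^2\delta_{ab}\frac{\vp(z)\tau(w)-\vp(w)\tau(z)}{z-w}.
\end{align*}
Add $[QJ_a(z)_\la J_b(w)]$, which is obtained from this by skew-symmetry. The terms containing $\la$ cancel. Using the Leibniz rule for divided differences and $c[z,w,w]+c[w,z,z]=(\pa c)[z,w]$, the rest is $-\ka_{abe}(QJ_e)[z,w]$, as required. The second bracket in \eqref{ope} involves only single contractions, which give
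$$
[QJ_a(z)_\la c_b(w)]+[J_a(z)_\la Qc_b(w)]=-\mathsf A_{de}(c_dc_e)[z,w]+\ka_{abe}T(\tau c_e)[z,w].
$$
This equals $-\ka_{abe}(Qc_e)[z,w]$. The bracket $[c_\la c]$ is trivially preserved. Hence $Q$ extends to a derivation.

The Jacobi identity gives $Q^2c=0$. In $Q^2J$, two contributions remain after the same cancellations. The Leibniz rule for $\hv T\pa$ leaves $-\hv([Tc,\pa c]+(\pa\tau)T^2c)$. By \eqref{traces}, the quasi-associativity formula applied to $\frac12\ka_{abe}\ka_{bdg}\no{(c_dc_g)J_e}$ leaves the negative of this. So the derivation $Q^2$ vanishes on the generators.
\end{proof}

Let $[c,J]_{\rm sym}$ be the average of the two normal orderings. By \eqref{traces},
\begin{equation}\label{Qsym}
QJ=-[c,J]_{\rm sym}+\vp Tc-\tau TJ.
\end{equation}

The generating function of the quadratic Hamiltonians is
\begin{equation}\label{Hy}
\cH(y)=\tfrac12\sum_rH_r(y)^2+\sum_{\beta>0}\sum_sX^s_{-\beta}(y)X^s_\beta(y)-\pa_y\rho(y).
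\end{equation}
Here $\{H_r\}$ is an orthonormal basis of $\hh$, and $\{X^s_{\pm\beta}\}$ are dual bases of the root spaces of $\hg$.

\begin{prop}\label{quad}
Let $\vs\in\cV_{\{z\}}$ satisfy $Q\vs\in\im(T,D_j)$ in $\cC^\tau_{\{z\}}$. Then there is $a\in\cV_{\{z,y\}}$, regular at $y=z$, such that $[\cH(y),\vs_{[0]}]=D_{j,z}\,a_{[0]}$.
\end{prop}

\begin{proof}
Up to a scalar function, $\cH(y)=\frac12\no{J_a(y)J_a(y)}_{[0]}-\hv D_{1,y}\mathsf d(y)$. Let $\mathsf T(y)$ be the derivation of $\cV_{\{z,y\}}$ given by $J(p)\mapsto-TJ[p,y]$. It induces the commutator with $-\mathsf d(y)$ on modes. By \eqref{modes}, $[\cH(y),b_{[0]}]=(\mathsf H(y)b)_{[0]}$, where
$$
\mathsf H(y)=\tfrac12\no{J_a(y)J_a(y)}_{(0)}+\hv D_{1,y}\mathsf T(y).
$$
By the Wick formula, the first summand sends $J(z)$ to
$$
(z-y)^{-1}[J(y),J(z)]_{\rm sym}-\vp[z,y]TJ(y)+\hv TJ[z,y,y].
$$
Therefore
$$
\mathsf H(y)J(z)=\frac{[J(y),J(z)]_{\rm sym}+\vp(y)TJ(z)-\vp(z)TJ(y)}{z-y}.
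$$
Let $\epsilon$ be an odd constant. The substitution $c(z)\mapsto\epsilon J[z,y]$, $\tau(z)\mapsto\epsilon\vp[z,y]$ respects \eqref{ope} and commutes with $T$ and $\pa_z$. By \eqref{Qsym}, it takes $QJ(z)$ to $\epsilon\mathsf H(y)J(z)$. Since $Q$ and $\mathsf H(y)$ are derivations, it takes $Q\vs$ to $\epsilon\mathsf H(y)\vs$. The proposition follows.
\end{proof}

\subsection{Expansion of the differential}\label{expansion}

For the rest of this section, we set $\tau=0$. Let $\cA$ be the free supercommutative $R_Z$-algebra on the variables $T^r\pa^qJ_a(p)$ and $T^r\pa^qc_a(p)$. Symmetrization of products of negative modes identifies $\cA$ with $\cC_Z$, compatibly with $T$, $\pa_p$ and $\operatorname{Aut}\fg$. The \emph{degree} of a monomial is its number of factors $J$, and its \emph{order} is its number of symbols $T$. Their sum is the conformal weight. Superscripts, as in $\cA^0$, indicate the ghost number.

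The differential and the normally ordered product respect conformal weight and do not raise the degree. So
$$
Q=Q_0+Q_1+\cdots,\qquad \no{ab}=ab+\mathsf m(a,b)+\cdots,
$$
where $Q_k$ raises the order by $k$ and $\mathsf m$ raises it by one. By \eqref{Qsym}, $Q_0$ is the derivation with $Q_0J=-[c,J]$ and $Q_0c=-\frac12[c,c]$, while $Q_1J=\vp Tc$.

For a variable $x$ and $n\ge0$, the mode $x_{(n)}$ lowers the total degree by at least one. Its leading part is a derivation $\bar x_{(n)}$. Expand the field of $a$ into creation and annihilation parts. Only terms with at most one annihilation part contribute to $\mathsf m$, and we find
\begin{equation}\label{m}
\mathsf m(a,b)=\tfrac12\{a,b\}+\sum_x\sum_{n\ge0}\frac{T^{n+1}}{(n+1)!}\Big(\frac{\pa a}{\pa x}\Big)\,\bar x_{(n)}b.
\end{equation}
Here $\pa/\pa x$ acts from the right, and $\{\,,\}$ is the Poisson bracket defined by the Lie superalgebra of negative modes.

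Put $\Phi(a,b)=Q_1(ab)-(Q_1a)b-(-1)^{|a|}aQ_1b$. The Leibniz rule for $Q$ gives
\begin{equation}\label{Phi}
\Phi(a,b)=-Q_0\mathsf m(a,b)+\mathsf m(Q_0a,b)+(-1)^{|a|}\mathsf m(a,Q_0b).
\end{equation}
The right side is a derivation in $b$. Hence $Q_1$ is a differential operator of order two. Take $a=J_a$, $b=J_b$ at the same point and symmetrize, which removes the terms with $\{\,,\}$. For $f\in\C[\fg]$, we obtain
\begin{equation}\label{Q1f}
Q_1f=\vp(\nabla f|Tc)+\tfrac12f''_{ab}\Big(\big([I_a,Tc]\big|[I_b,\pa J]\big)-\big([I_a,TJ]\big|[I_b,\pa c]\big)\Big).
\end{equation}

\subsection{Reduction to a Kostant slice}\label{slice}

Let $\fs=e_-+\fg^{e_+}$ be a Kostant slice, and let $\mathfrak m=[e_+,\fg]$. By \cite{Ko}, the $P_i$ are coordinates on $\fs$. For $y\in\fs$, the vectors $\nabla P_i(y)$ form a basis of the abelian algebra $\fg^y$, and $\fg=\fg^y\oplus\mathfrak m=[y,\fg]\oplus\fg^{e_+}$.

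Let $\widehat\cA$ be obtained from $\cA$ by completing $\C[\fg]$ along $\fs$ in each undifferentiated variable $J(p)$. The operators $Q_0$, $Q_1$ and $\mathsf m$ extend to $\widehat\cA$ by the formulas above. The identities between them extend by continuity.

At each point of $Z$, we can write $J=gyg^{-1}$ with $y\in\fs$, $g=e^b$ and $b$ a formal coordinate on $\mathfrak m$. Since $y$ is a function of the $P_i(J)$, we have $Q_0y=0$. So $\bar c=g^{-1}cg+g^{-1}Q_0g$ commutes with $y$, and we write $\bar c=\sum_i\gamma_i\nabla P_i(y)$. As $Q_0\bar c=-\frac12[\bar c,\bar c]=0$, we get $Q_0\gamma_i=0$. The elements $P_i$, $\gamma_i$, $b$, $Q_0b$ and their derivatives form a new system of coordinates on $\widehat\cA$.

Let $\cB\subset\widehat\cA$ be the polynomial $R_Z$-algebra in the derivatives of the $P_i$ and $\gamma_i$. Note that $\cB^0\subset\cA^0$. Let $r:\widehat\cA\to\cB$ be the homomorphism that sets $b$, $Q_0b$ and their derivatives to zero. The Poincar\'e lemma gives an operator $\mathsf k$ such that
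\begin{equation}\label{homotopy}
1-r=Q_0\mathsf k+\mathsf kQ_0.
\end{equation}
Both $r$ and $\mathsf k$ are $R_Z$-linear, preserve the order, and commute with $T$ and $\pa_p$.

We denote by $\cF$, $\widehat\cF$ and $\overline\cF$ the quotients of $\cA$, $\widehat\cA$ and $\cB$ by the images of $T$ and of one twisted derivative $D=D_j$ for each point. All the operators above act on these quotients.

Setting only $Q_0b$ and its derivatives to zero amounts to the substitution $c=\sum_i\gamma_i\nabla P_i(J)$. This kills $\im Q_0$ and fixes $\cB$. Hence it computes $r$ on $Q_0$-closed elements. In particular, for one point and a $Q_0$-closed class $\omega=\int(c|\zeta)\in\cF^1$,
\begin{equation}\label{romega}
r\omega=\int\sum_i\gamma_i\zeta_i,\qquad\text{where }\zeta_i=(\nabla P_i(J)|\zeta)\text{ lies in }\cB^0.
\end{equation}

Define $\bQ=rQ_1|_{\cB}$. By \eqref{Phi}, $\bQ$ is a derivation of $\cB$. By \eqref{homotopy} and $Q_0Q_1=-Q_1Q_0$,
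\begin{equation}\label{intertwine}
rQ_1\omega=\bQ r\omega\qquad\text{whenever }Q_0\omega=0,
\end{equation}
both in $\widehat\cA$ and in $\widehat\cF$.

An element of $\cB$ is determined by its restriction to $\fh$-valued $J=x$. For $f\in\C[\fg]^G$, the Hessian at $x$ acts on $\fg_\alpha$ by $\alpha(\nabla f)/\alpha(x)$. So \eqref{Q1f} yields
\begin{equation}\label{barQf}
\bQ f=F(\nabla f,Tx,\pa c)-F\Big(\nabla f,\pa x-\frac{\vp}{\hv}x,Tc\Big),\qquad c=\sum_i\gamma_i\nabla P_i(x).
\end{equation}
Put $\dot P_i=\pa P_i-(m_i+1)\vp P_i/\hv$. In vector notation, \eqref{barQf} says that
$$
\bQ P=\Pi\gamma,\qquad \Pi=\sM(TP)\,\pa-\sM(\dot P)\,T+L,
$$
where $L$ is a matrix over $\cB^0$ of order one. The adjoint operator is
$$
\Pi^*\eta=T\big(\sM(\dot P)\eta\big)-D\big(\sM(TP)\eta\big)+L^t\eta.
$$
For $\theta\in\cB^0$, the coefficient of $\gamma$ in $\int\bQ\theta$ is $\Pi^*(\delta\theta/\delta P)$.

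\begin{lem}\label{inj}
Let $\cN$ be an $R_{\{z\}}$-module with compatible operators $T$ and $D$. Suppose that $\cN$ is graded by order, and that $T$ is injective on it in positive order. Then $\Pi^*$ is injective in positive order on $(\cB^0\otimes_{R_{\{z\}}}\cN)^\ell$. The same holds for $\Pi$, with $\pa$ in place of $D$.
\end{lem}

\begin{proof}
Grade by the number of factors $T^r\pa^qP_i$ with $r\ge1$. Let $T'$ be the part of $T$ which preserves this grading. Both operators are equal to $\pm\sM(\dot P)T'$ plus terms that raise it. The matrix $\sM(\dot P)$ is injective, since its leading part $\sM(\pa P)$ has nonzero determinant. The operator $T'$ is injective in positive order. This follows as in Lemma \ref{free} when the grading is positive, and from the hypothesis when it is zero.
\end{proof}

\begin{cor}
We have $\bQ^2=0$.
\end{cor}

\begin{proof}
By \eqref{intertwine}, $\bQ^2P_i=rQ_1^2P_i=-rQ_0Q_2P_i=0$. So the derivation $\bQ^2$ kills $\cB^0$, and $0=\bQ^2(\bQ P)=\Pi(\bQ^2\gamma)$. Lemma \ref{inj} gives $\bQ^2\gamma=0$.
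\end{proof}

\section{Local Hamiltonians}\label{local}

In this section, we show that every $f\in\cW_j$ is the leading term of a $Q$-closed class and that these classes commute.

\subsection{Vanishing of obstructions}

In this subsection, $Z=\{z\}$ and $\tau=0$.

\begin{lem}\label{lift}
Let $\omega\in\cF^1$ be $G$-invariant, with $Q_0\omega=0$ and $r\omega=0$. Then $\omega\in Q_0\cF^0$.
\end{lem}

\begin{proof}
By \eqref{romega}, we may assume that $\omega$ is homogeneous of degree $n$. If $n=0$, then $\omega=0$ because $\fg^G=0$. Let $n>0$. By \eqref{homotopy}, $\omega=Q_0\theta$ for some $\theta\in\widehat\cF^0$.

For $X\in\fg$, let $\iota_X=X_a\,\pa/\pa c_a$. Then $[Q_0,\iota_X]$ is the action of $X$. The class $\iota_X\omega$ is $Q_0$-closed, hence $\fg$-invariant. It also depends equivariantly on $X$, so it is zero. Therefore $\theta$ is $\fg$-invariant. Its variational derivative $\eta=\delta\theta/\delta J$ is then an equivariant formal map from a neighborhood of $\fs$ to a finite-dimensional $G$-module $E$, and it is polynomial along $\fs$.

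By \cite{Ko}, there are $\dim E^{\fh}$ equivariant polynomial maps $\fg\to E$ whose values are linearly independent at every regular element. At a semisimple $y\in\fs$, these values span $E^{\fg^y}$. So $\eta|_\fs$ is a combination of these maps with coefficients in $\C[\fs]=\C[\fg]^G$. Since $\fs$ is transversal to the orbits, $\eta$ is polynomial.

Finally, $Q_0$ commutes with the degree operator, and Euler's identity gives $Q_0\int(J|\eta)=n\omega$. This holds in $\cF^1$, because $\cF^1\cong\cA^0\otimes\fg$ embeds in $\widehat\cF^1$.
\end{proof}

\begin{prop}\label{vanish}
Let $\omega\in\overline\cF^1$ have order $k\ge3$, with $\bQ\omega=0$. Then $\omega=\int\bQ\theta$ for some $\theta\in\cB^0$ of order $k-1$.
\end{prop}

\begin{proof}
Let $\Delta=\det\sM(\dot P)$ and $\cB'=\cB[\Delta^{-1}]$. Call the order minus the ghost number the \emph{excess}. It is preserved by $\bQ$.

\emph{Step 1: $\cB'$ is acyclic in positive excess.}
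The element $\bQ T^r\pa^qP$ equals $-\sM(\dot P)T^{r+1}\pa^q\gamma$ plus terms in lexicographically lower derivatives of $\gamma$. Hence $\cB'$ is freely generated, over its part of order and ghost number zero, by
$$
T^r\pa^qP_i\ \ (r\ge1),\qquad \bQ T^r\pa^qP_i\ \ (r\ge0),\qquad \pa^q\gamma_i.
$$
Let $\mathsf s$ be the odd derivation, linear over that part, which sends $\bQ T^r\pa^qP_i$ to $rT^r\pa^qP_i$ and kills the other generators. Since $\bQ\pa^q\gamma_i$ has order one, it is killed by $\mathsf s$. So $[\bQ,\mathsf s]$ multiplies a monomial by its excess plus its number of factors $\pa^q\gamma_i$. This operator is invertible in positive excess.

\emph{Step 2: $\omega$ is exact over $\cB'$.}
Choose a density $a$ for $\omega$, and write $\bQ a=Ta_1+Da_2$. Then $T\bQ a_1+D\bQ a_2=0$. By Lemma \ref{free} applied to the variables $\gamma_i$, there is $a_3$ with $\bQ a_1=Da_3$, $\bQ a_2=-Ta_3$ and $\bQ a_3=0$. All these elements have excess at least $k-2>0$. By Step 1, we can solve in turn
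$$
a_3=\bQ b_3,\qquad a_1-Db_3=\bQ b_1,\qquad a_2+Tb_3=\bQ b_2,\qquad a-Tb_1-Db_2=\bQ\theta,
$$
with $\theta\in\cB'^0$ of order $k-1$.

\emph{Step 3: removal of the denominators.}
Let $\eta=\delta\theta/\delta P$. Then $\Pi^*\eta$ is polynomial. Use $\dot P$ and its derivatives as variables in place of $\pa P$ and its derivatives. Suppose that $\eta$ has a pole of order $n\ge1$ along an irreducible factor $\pi(P,\dot P)$ of $\Delta$. The coefficient of $\pi^{-n-1}$ in $\Pi^*\eta$ must vanish, so the matrix
$$
(T\pi)\,\sM(\dot P)-(\pa\pi)\,\sM(TP)
$$
is singular modulo $\pi$. By Lemma \ref{detM}, $\pi$ depends on some $\dot P_i$. As a polynomial in $\pa\dot P_i$, the determinant of this matrix has leading coefficient $\pm(\pa\pi/\pa\dot P_i)^\ell\det\sM(TP)$. This is not divisible by $\pi$, a contradiction. So $\eta$ is polynomial.

Decompose $\theta$ by degree, where $\deg P_i=m_i+1$. The components of degree at most zero have zero variational derivatives, as these are polynomials of negative degree. Euler's identity replaces the other components by polynomials with the same variational derivatives. This does not change $\int\bQ\theta$.
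\end{proof}

\subsection{Existence and rigidity}

The next lemma concerns the quotient $\cF$ for one or two points. For one point, we also allow $\cA$ to be tensored with the span of the $\pa^q\tau$, regarded as coefficients on which $T$ and $Q$ vanish.

\begin{lem}\label{rigid}
If $\theta\in\cF^0$ is $Q$-closed and its component of order zero vanishes, then $\theta=0$.
\end{lem}

\begin{proof}
The map $\cF^0\to\widehat\cF^0$ is injective. Indeed, an element of the kernel has zero variational derivatives, so it has a density free of $J$. Evaluation at a constant point of $\fs$ shows that this density represents zero. For two points, apply this argument at one point at a time.

Suppose that $\theta\ne0$, and let $\theta_k$ be its component of lowest order $k\ge1$. Then $Q_0\theta_k=0$ and $Q_1\theta_k\in\im Q_0$. So $\theta_k=r\theta_k$ by \eqref{homotopy}, and $\bQ r\theta_k=0$ by \eqref{intertwine}. Hence $\Pi^*$ kills $\delta(r\theta_k)/\delta P(z)$.

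We apply Lemma \ref{inj}. For two points, $\cN$ is the algebra of the variables $P(w)$ over $R_Z$, taken modulo the twisted derivative in $w$. It satisfies the hypothesis by Lemma \ref{free}. We conclude that $\delta(r\theta_k)/\delta P(z)=0$, and likewise at $w$. Euler's identity gives $r\theta_k=0$, a contradiction.
\end{proof}

Besides the conformal weight, $\cC_{\{z\}}$ is graded by \emph{weight}, where $J$, $\vp$ and $\pa$ have weight one, and $c$ and $T$ have weight zero. The differential preserves it.

\begin{thm}\label{exist}
For every $f\in\cW_j$ there is a $G$-invariant $\vs_f\in\cV_{\{z\}}$, of weight and conformal weight $j+1$, whose component of order zero is $f(J)$ and which satisfies $Q\vs_f\in\im(T,D_j)$ in $\cC^\tau_{\{z\}}$. It is unique modulo $\im(T,D_j)$.
\end{thm}

\begin{proof}
We first set $\tau=0$. Let $\sigma$ be the Chevalley involution. It acts by $-1$ on $\fh$, and hence by $(-1)^{\deg}$ on $\cB^0$. We construct $\vs$ in the subspace of $G$-invariants of the stated weights on which $\sigma=(-1)^{j+1}$. The projection onto this subspace commutes with the $Q_k$, and we apply it to every correction without further mention.

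Start with $\vs=f(J)$, so that $Q_0\vs=0$. Suppose that $\int Q\vs=\omega_k+\omega_{k+1}+\cdots$, where $\omega_i$ has order $i$ and $k\ge1$. From $Q^2=0$ and \eqref{intertwine}, we get $Q_0\omega_k=0$ and $\bQ r\omega_k=0$. We claim that
$$
r\omega_k=\int\bQ\theta_1,
$$
where $\theta_1\in\cB^0$ has order $k-1$, and $\theta_1=0$ if $k\le2$.

For $k=1$, we have $r\omega_1=\int\bQ f$. By \eqref{pde} and \eqref{barQf},
$$
\frac j{\hv}\bQ f=(T\nabla f|\pa c)-(D_j\nabla f|Tc)=T(\nabla f|\pa c)-D_j(\nabla f|Tc).
$$
So $r\omega_1=0$. For $k=2$, consider the coefficients $\zeta_i$ in \eqref{romega}. The involution acts on $\zeta_i$ by $(-1)^{j+m_i}$, while $\zeta_i$ has degree $j+m_i-1$. So $\zeta_i=0$. For $k\ge3$, the claim is Proposition \ref{vanish}.

By Lemma \ref{lift}, $\omega_k-\int Q_1\theta_1=\int Q_0\theta_2$ with $\theta_2\in\cA^0$ of order $k$. As $Q_0\theta_1=0$, replacing $\vs$ by $\vs-\theta_1-\theta_2$ increases $k$. The order cannot exceed the conformal weight, so the process ends with $\int Q\vs=0$.

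Now restore $\tau$, and give it conformal weight $-1$. Then $\int Q\vs=\theta$, where $\theta$ is linear in $\tau$ and free of $c$. The part of the identity $Q\theta=0$ that is linear in $\tau$ says that $\theta$ is closed in the sense of Lemma \ref{rigid}. The coefficients of the $\pa^q\tau$ in $\theta$ have conformal weight $j+2$ and degree at most $j+1$, so they have positive order. Hence $\theta=0$. Uniqueness also follows from Lemma \ref{rigid}.
\end{proof}

We choose $\vs_f$ to depend linearly on $f$, and we put $S_f(z)=(\vs_f)_{[0]}$.

\subsection{Commutativity}

\begin{thm}\label{comm}
Let $f\in\cW_j$ and $f'\in\cW_{j'}$. There are operator-valued rational functions $A_1,A_2,A_3$, regular on $U\times U$, such that
$$
[S_f(z),S_{f'}(w)]=D_{j,z}A_1+D_{j',w}A_2,\qquad [\cH(y),S_f(z)]=D_{j,z}A_3.
$$
If $\chi=0$, the commutator of $S_f(z)$ with any element of the diagonal copy of $\hg$ lies in $\im D_j$.
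\end{thm}

\begin{proof}
The statement about $\cH(y)$ is Proposition \ref{quad}.

The class of $a=\vs_f(z)_{(0)}\vs_{f'}(w)$ modulo $\im(T,D_{j,z},D_{j',w})$ is $Q$-closed. Its component of order zero is
$$
-\big([\nabla f(J(z)),\nabla f'(J(w))]\,\big|\,J[z,w]\big).
$$
This vanishes because $[\nabla f(J),J]=0$ for every invariant polynomial $f$. By Lemma \ref{rigid}, we have $a\equiv D_{j,z}a_1+D_{j',w}a_2$ modulo $\im T$, with $a_1,a_2\in\cV_{\{z,w\}}$.

It remains to remove the poles at $w=z$. Expand in $\epsilon=w-z$, with coefficients in $\cV_{\{z\}}/\im T$. The expansion of $a$ is regular. Multiply by
$$
\mathsf u=(\cP(w)/\cP(z))^{-j'/\hv}\in R_{\{z\}}[[\epsilon]]
$$
and take the residue. This gives $D_{j+j'}\Res(\mathsf ua_1)=0$, so $\Res(\mathsf ua_1)=0$ by Lemma \ref{free}. Hence the polar part of $a_1$ is that of $D_{j',w}a_0$ for some $a_0\in\cV_{\{z\}}[\epsilon^{-1}]$. Replace $a_1$ by $a_1-D_{j',w}a_0$ and $a_2$ by $a_2+D_{j,z}a_0$. Then $a_1$ is regular. So is $a_2$, since $D_{j',w}$ increases the order of a pole. Now take zero modes and use \eqref{modes}.

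Finally, let $\chi=0$, and let $\Delta_a$ be the diagonal currents in the affine vertex algebra of the Takiff sum. Adjoin odd central fields $\phi_a$, independent of $z$. The substitution $c_a(z)\mapsto\phi_a$, $\tau\mapsto0$ respects \eqref{ope}. By \eqref{Qdef}, it turns $Q|_{\cV_{\{z\}}}$ into the derivation
$$
(\phi_a\Delta_a)_{(0)}=\sum_{n\ge0}\frac{T^n\phi_a}{n!}\Delta_{a(n)}.
$$
Apply this to $\vs_f$ and take the variational derivative in $\phi_a$. By skew-symmetry, $(\vs_f)_{(0)}\Delta_a\in\im D_j$. So \eqref{modes} gives the claim for all modes of $\Delta_a$. The diagonal elements $K$ and $\mathsf d$ commute with $S_f(z)$.
\end{proof}

Integration over cycles gives Theorem \ref{main2}, since each $S_\xi$ below differs from some $S_f$ by a scalar function.

\section{The Bethe ansatz}\label{bethe}

In this section, we compute the action of $S_f(z)$ on Bethe vectors and identify the eigenvalues with periods of opers. We work in a Verma module in which the currents at $z$ and at the Bethe roots are independent.

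\subsection{Universal Verma modules}\label{verma}

Fix the colors $i_k$, distinct points $w_k\in\C$, and vectors $\pa^q\La(w_k)\in\hh^*$ for $q\ge0$, such that \eqref{BAE} holds. Let $Z\subset\{y,z\}$ be a set of variable points, and put $Z^+=Z\cup\{w_1,\ldots,w_n\}$. Let $B_Z$ be the algebra generated by the points of $Z$, the inverses of the differences of distinct points of $Z^+$, and independent variables $\pa^q\La(p)$ for $p\in Z$.

Let $\mathcal O_Z$ be the $B_Z$-span of the functions $(p-t)^{-q-1}$, $p\in Z^+$, and write $X(p)=X\otimes(p-t)^{-1}$. Let $\MM_Z=U(\hn_-\otimes\mathcal O_Z)\bv$ be the Verma module over $\hg\otimes\mathcal O_Z$ with
$$
\pa^qH(p)\bv=\pa^q\La(p)(H)\bv,\qquad H\in\hh,\ p\in Z^+.
$$
It is a module over $\cV_Z$, and $\pa_z$ acts on it compatibly.

For $p\in Z^+$, let $\VV_p$ be the right module over $\hn_-\otimes B_Z(\!(t-p)\!)$ induced from the trivial module over $\hn_-\otimes B_Z[[t-p]]$. We denote its generator by $1$. By the Poincar\'e--Birkhoff--Witt theorem, Laurent expansion gives an isomorphism
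\begin{equation}\label{tensor}
\MM_Z\longrightarrow\bigotimes_{p\in Z^+}\VV_p,\qquad x\bv\mapsto(1\otimes\cdots\otimes1)\,x,
\end{equation}
where the tensor product is over $B_Z$. Each factor is graded by the height of roots, and $\pa_z$ preserves these gradings.

Let $\mathsf f_i\in\hn_-$ be the Chevalley generators. The \emph{Bethe vector} $\psi\in\MM_Z$ is the element with factor $1\cdot\mathsf f_{i_k}(w_k)$ at $w_k$ and factor $1$ at each point of $Z$. For a module $M$ as in the introduction, the currents \eqref{current} define a map from $\MM_{\{z\}}$ to $M$-valued rational functions of $z$. The Bethe vector of $M$ is the image of $\psi$. For regular singularities and $\chi=0$, it is the Schechtman--Varchenko vector, up to sign (see \cite{FFR}):
$$
\sum\ \prod_{i=1}^N\frac{\mathsf f^{(i)}_{i_{k_1}}\cdots\mathsf f^{(i)}_{i_{k_s}}}{(w_{k_1}-w_{k_2})\cdots(w_{k_{s-1}}-w_{k_s})(w_{k_s}-z_i)}\,\bv.
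$$
The sum is over all ways of distributing $1,\ldots,n$ into $N$ ordered lists $(k_1,\ldots,k_s)$, one for each $i$.

Define $u(p)$ by \eqref{miura}. For $p\in Z$, let $\varepsilon_p$ be the projection of \eqref{tensor} onto the part of height zero in $\VV_p$. It sends $x\bv$ to the result of applying $x$ to the generator of the product of the other factors. Therefore
\begin{equation}\label{eps}
\varepsilon_p\,\pa^qX(p)=0\ \ (X\in\hn_-),\qquad
\varepsilon_p\,H(p)=\big(\La(p)(H)+\mathsf h_H(p)\big)\varepsilon_p\ \ (H\in\hh).
\end{equation}
Here $\mathsf h_H(p)$ is the operator induced by $\ad(H\otimes(p-t)^{-1})$ on the other factors. It does not involve $\La$. The second formula may be differentiated in $p$. On $\psi$, the operator $\La(p)(H)+\mathsf h_H(p)$ acts by the scalar $-u(p)(H)$.

\begin{lem}\label{quadBA}
In $\MM_{\{y\}}$, we have $\cH(y)\psi=e(y)\psi$, where $e(y)=\frac12(u(y)|u(y))+(\rho|\pa_yu(y))$.
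\end{lem}

\begin{proof}
For tensor products of Verma modules with regular singularities, this is the Bethe ansatz for the quadratic Hamiltonians, valid for every symmetrizable Kac--Moody algebra \cite{SV,RV}, \cite[Appendix A]{LVY1}.

It suffices to check our identity for numerical values of the variables. The identity involves finitely many functions $(p-t)^{-q-1}$ and finitely many values $\pa^q\La(p)$. Choose points $z_1,\ldots,z_N$ on which these functions are linearly independent. We can then choose weights $\la_i$ so that $\sum_i\la_i/(p-z_i)$ reproduces the given values of $\La$ and its derivatives. The ordered monomials in the corresponding elements of $\hn_-\otimes\mathcal O_{\{y\}}$ remain linearly independent in the tensor product of the Verma modules of highest weights $\la_i$. So the identity follows from the known case.
\end{proof}

\subsection{Eigenvalues}

Let $f\in\cW_j$. The operator $S_f(z)$ commutes with the diagonal copy of $\hh$. Write it as a sum of ordered monomials with the factors from $\hn_-$ on the left. Its purely Cartan part defines $E_f\in\cR$ by
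$$
S_f(z)\bv=E_f(-\La(z))\bv.
$$
Every other monomial begins with a factor from $\hn_-$. The polynomial $E_f$ has weight $j+1$, and
\begin{equation}\label{lead}
E_f(u)=f(-\bar u)+(\text{terms containing $\vp$ or a derivative}).
\end{equation}

\begin{thm}\label{eigen}
In $\MM_{\{z\}}$, we have $S_f(z)\psi\equiv E_f(u(z))\psi$ modulo $\im D_j$.
\end{thm}

\begin{proof}
Put $\Psi=S_f(z)\psi$. By Proposition \ref{quad} and Lemma \ref{quadBA},
$$
\big(\cH(y)-e(y)\big)\Psi\in D_{j,z}\MM_{\{y,z\}}.
$$
Apply $\varepsilon_y$, which commutes with $D_{j,z}$ and fixes $\Psi$. By \eqref{Hy} and \eqref{eps}, the left side becomes
$$
\Big(\tfrac12\big(\La(y)+\mathsf h(y)\,\big|\,\La(y)+\mathsf h(y)\big)-\pa_y\big(\rho\,\big|\,\La(y)+\mathsf h(y)\big)-e(y)\Big)\Psi.
$$
The variables $\La(y)$ occur in none of $\Psi$, $\mathsf h(y)$ and $D_{j,z}$. Differentiate with respect to $\La(y)$ in the direction of an element $H\in\hh$ with $\alpha_i(H)=1$ for all $i$. We obtain
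$$
\Big(\mathsf h_H(y)+\sum_{k=1}^n\frac1{y-w_k}\Big)\Psi\in\im D_{j,z}.
$$
Now take the residue at $y=z$, which commutes with $D_{j,z}$. The residue of $\mathsf h_H(y)$ is $\ad H$ acting on the factor $\VV_z$, that is, minus the height in this factor. Since $D_j$ preserves this height, every component of $\Psi$ of positive height in $\VV_z$ lies in $\im D_j$.

Hence $\Psi\equiv\varepsilon_z\Psi$. By \eqref{eps}, only the Cartan part of $S_f(z)$ contributes to $\varepsilon_z\Psi$, and it gives $E_f(u(z))\psi$.
\end{proof}

\subsection{Identification with opers}\label{ident}

\begin{lem}\label{Einv}
The polynomial $E_f$ is invariant in the sense of Section \ref{opers}.
\end{lem}

\begin{proof}
Fix $i$. Apply Theorem \ref{eigen} with one Bethe root $w$ of color $i$, and expand in powers of $z-w$. The series $S_f(z)\psi$ is regular, and $\psi=\mathsf f_i(w)\bv\ne0$. Therefore
\begin{equation}\label{res}
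\Res_{z=w}\cP(z)^{-j/\hv}E_f\Big(\frac{\alpha_i}{z-w}-\La(z)\Big)=0
\end{equation}
for every formal power series $\La(z)$ at $w$ with $\La(w)(\alpha_i^\vee)=0$.

Adjoin to $\cR$ a variable $a$ with $\pa a=-a^2-u_ia$. For $b\in\cR$, we have
$$
D_j(ba^k)=(D_jb-ku_ib)a^k-kba^{k+1}.
$$
Hence there is $b_1\in\cR$ such that
\begin{equation}\label{ric}
E_f(u+a\alpha_i)-E_f(u)\equiv b_1a\quad\text{modulo }D_j(a\cR[a]).
\end{equation}
Let $u$ be any formal power series at $w$. The Riccati equation for $a$ has a solution of the form $a=(z-w)^{-1}-\frac12u_i(w)+\cdots$. The series $u+a\alpha_i$ is then of the form allowed in \eqref{res}. Taking residues in \eqref{ric}, we find that $b_1$ vanishes at $w$. As $u$ is arbitrary, $b_1=0$. Reducing \eqref{ric} modulo $a^2$ gives $\Theta_iE_f\in D_j(g\cR)$.
\end{proof}

\begin{thm}\label{main}
There is a linear isomorphism $\fa_j^*\to\cW_j$, $\xi\mapsto f$, such that the operator
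$$
S_\xi(z)=S_f(z)-(E_f-v_\xi)\big|_{\bar u=0}
$$
has the following property. For every module $M$ as in the introduction and every solution of \eqref{BAE}, there is an $M$-valued rational function $Y(z)$, with poles only at the $z_i$, the $w_k$ and infinity, such that
$$
S_\xi(z)\psi=v_\xi(u(z))\,\psi+D_jY(z).
$$
\end{thm}

\begin{proof}
By Lemma \ref{Einv}, $f\mapsto E_f|_{\vp=0}$ maps $\cW_j$ to the space in Theorem \ref{FF}(ii). This map is injective by \eqref{lead}, and hence bijective by Lemma \ref{dimW}. So every $\xi$ determines a unique $f$ with $(E_f-v_\xi)|_{\vp=0}\in\im\pa$.

The element $(E_f-v_\xi)|_{\bar u=0}$ is a differential polynomial in $\vp$ alone, so it is invariant. By Corollary \ref{FFphi},
$$
E_f-v_\xi-(E_f-v_\xi)\big|_{\bar u=0}\in D_j\cR.
$$
Combine this with Theorem \ref{eigen}, and map $\MM_{\{z\}}$ to $M$-valued rational functions.
\end{proof}

Multiplying by $\cP^{-j/\hv}$ and integrating over $\Gamma$, we obtain Theorem \ref{main1}.

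\begin{thebibliography}{EHMM}

\bibitem[B+]{BF} K. Budzik, D. Gaiotto, J. Kulp, B. R. Williams, J. Wu and M. Yu, \emph{Semi-chiral operators in 4d $\mathcal N=1$ gauge theories}, JHEP \textbf{05} (2024), 245.

\bibitem[ChL]{ChL} W. K. Cheong and N. Lam, \emph{Dualities of Gaudin models with irregular singularities for general linear Lie (super)algebras}, arXiv preprint, July 2025.

\bibitem[DS]{DS} V. Drinfeld and V. Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. \textbf{30} (1985), 1975--2036.

\bibitem[Du]{Du} B. Dubrovin, \emph{On almost duality for Frobenius manifolds}, arXiv:math/0307374.

\bibitem[EF]{EF} B. Enriquez and E. Frenkel, \emph{Equivalence of two approaches to integrable hierarchies of KdV type}, Comm. Math. Phys. \textbf{185} (1997), 211--230.

\bibitem[EHMM]{EHMM} J. M. Evans, M. Hassan, N. J. MacKay and A. J. Mountain, \emph{Local conserved charges in principal chiral models}, Nuclear Phys. B \textbf{561} (1999), 385--412.

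\bibitem[FF1]{FF1} B. Feigin and E. Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math. \textbf{1620}, Springer, 1996, 349--418.

\bibitem[FF2]{FF2} B. Feigin and E. Frenkel, \emph{Kac--Moody groups and integrability of soliton equations}, Invent. Math. \textbf{120} (1995), 379--408.

\bibitem[FF3]{FF3} B. Feigin and E. Frenkel, \emph{Quantization of soliton systems and Langlands duality}, arXiv:0705.2486.

\bibitem[FFR]{FFR} B. Feigin, E. Frenkel and N. Reshetikhin, \emph{Gaudin model, Bethe ansatz and critical level}, Comm. Math. Phys. \textbf{166} (1994), 27--62.

\bibitem[FFTL]{FFTL} B. Feigin, E. Frenkel and V. Toledano Laredo, \emph{Gaudin models with irregular singularities}, Adv. Math. \textbf{223} (2010), 873--948.

\bibitem[FS]{FS} M. Feigin and A. Silantyev, \emph{Singular polynomials from orbit spaces}, arXiv:1110.1946.

\bibitem[FY]{FY} T. Franzini and C. Young, \emph{Quartic Hamiltonians, and higher Hamiltonians at next-to-leading order, for the affine $\mathfrak{sl}_2$ Gaudin model}, arXiv:2205.15815.

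\bibitem[Ge]{Ge} E. Getzler, \emph{A Darboux theorem for Hamiltonian operators in the formal calculus of variations}, Duke Math. J. \textbf{111} (2002), 535--560.

\bibitem[Ka]{Ka} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[KW]{KW} V. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004), 400--458.

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963), 327--404.

\bibitem[KLT]{KLT} G. Kotousov, S. Lacroix and J. Teschner, \emph{Integrable sigma models at RG fixed points: quantisation as affine Gaudin models}, Ann. Henri Poincar\'e \textbf{25} (2024), 843--1006.

\bibitem[LMV]{LMV} S. Lacroix, M. Magro and B. Vicedo, \emph{Local charges in involution and hierarchies in integrable sigma-models}, JHEP \textbf{09} (2017), 117.

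\bibitem[LM]{LM} S. Lacroix and A. Molines, \emph{On the integrable structure of the SU(2) Wess--Zumino--Novikov--Witten model}, arXiv:2601.20960.

\bibitem[LVY1]{LVY1} S. Lacroix, B. Vicedo and C. Young, \emph{Affine Gaudin models and hypergeometric functions on affine opers}, Adv. Math. \textbf{350} (2019), 486--546; arXiv:1804.01480.

\bibitem[LVY2]{LVY2} S. Lacroix, B. Vicedo and C. Young, \emph{Cubic hypergeometric integrals of motion in affine Gaudin models}, arXiv:1804.06751.

\bibitem[MV]{MV} E. Mukhin and A. Varchenko, \emph{Critical points of master functions and flag varieties}, Commun. Contemp. Math. \textbf{6} (2004), 111--163.

\bibitem[RV]{RV} N. Reshetikhin and A. Varchenko, \emph{Quasiclassical asymptotics of solutions to the KZ equations}, in: Geometry, topology, and physics, International Press, 1995, 293--322.

\bibitem[Ry]{Ry} L. Rybnikov, \emph{The argument shift method and the Gaudin model}, Funct. Anal. Appl. \textbf{40} (2006), 188--199.

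\bibitem[Sa]{Sa} K. Saito, \emph{On a linear structure of the quotient variety by a finite reflexion group}, Publ. Res. Inst. Math. Sci. \textbf{29} (1993), 535--579.

\bibitem[SV]{SV} V. Schechtman and A. Varchenko, \emph{Arrangements of hyperplanes and Lie algebra homology}, Invent. Math. \textbf{106} (1991), 139--194.

\bibitem[Vi]{Vi} B. Vicedo, \emph{On integrable field theories as dihedral affine Gaudin models}, Int. Math. Res. Not. (2020), 4513--4601.

\bibitem[VY]{VY} B. Vicedo and C. Young, \emph{$(\mathfrak{gl}_M,\mathfrak{gl}_N)$-dualities in Gaudin models with irregular singularities}, SIGMA \textbf{14} (2018), 040.

\bibitem[Zh]{Zh} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. \textbf{9} (1996), 237--302.

\end{thebibliography}

\end{document}
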